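\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclarePairedDelimiter{\inn}{\langle}{\rangle}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diva}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
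\newcommand{\J}{\mathcal J}
\newcommand{\Ent}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\Cl}{\mathcal C}

\title[Isoperimetry in higher rank symmetric spaces]{Isoperimetry and symmetry in higher rank symmetric spaces of non-compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study whether the isoperimetric regions of a symmetric space $G/K$ of non-compact type and higher rank are $K$-invariant and convex. We prove that they are, for all volumes, in $\operatorname{SL}(3,\mathbb H)/\operatorname{Sp}(3)$ and $\operatorname E_{6(-26)}/\operatorname F_4$. In every irreducible space of dimension $n$ and for every volume, we show that $K$-invariant convex bodies are optimal up to a factor $1+C/\sqrt n$, with $C$ universal. This follows from a solution of the entropic form of the problem in all symmetric spaces of non-compact type: the density of given entropy and least Fisher information is unique up to isometries, $K$-invariant and log-concave.
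\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivations}
Let $M=G/K$ be a symmetric space of non-compact type and dimension $n$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $o$. A set $E$ of finite perimeter and volume $v>0$ is an \emph{isoperimetric region} if
\[
\Per(E)=I_M(v):=\inf\{\Per(E'):\Vol(E')=v\}.
\]
In rank one, the Gromov--Ros conjecture \cite[6.28$\frac12_+$]{Gromov} predicted that these regions are geodesic balls. Silini \cite{Silini} proved that balls are quantitatively stable under small $C^1$-perturbations, and obtained from this a quantitative proof for small volumes. The full conjecture was recently settled by Kalaj \cite{Kalaj}.

In higher rank $K$ is not transitive on geodesic spheres, the spheres do not have constant mean curvature, and there is no explicit candidate. The question, which goes back to Hsiang and Hsiang \cite{HH,Hsiang}, is whether isoperimetric regions are still $K$-invariant up to an isometry, and whether they are determined by their volume. Their convexity is recorded as a conjecture by John \cite{John}. Invariance is known in products of real hyperbolic and Euclidean spaces \cite{HH}, and for small volumes \cite{Nardulli}. The Cheeger constant $\inf_vI_M(v)/v$ is also known \cite{Wang}. To our knowledge, neither invariance nor convexity has been proved for all volumes in any irreducible space of higher rank. These spaces have no reflections in hypersurfaces, so classical symmetrization does not apply. They contain flats, so comparison with a space of constant curvature, as in \cite{ADNR}, gives only the Euclidean bound.

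As in \cite{Kalaj}, and in the work of Frank and Lieb \cite{FL} on sharp functional inequalities, we choose a center that makes $n$ variations admissible and then add up the second variations. The difficulty in higher rank is that the variations must cost nothing on a solution that we do not know. We give two ways around this.

In the first part we use vector fields tangent to the $K$-orbits, which preserve every $K$-invariant set. They play the role of the conformal fields in the argument of Lawson and Simons \cite{LS}. For the root system $A_2$ with multiplicity at least four, the resulting sum has a sign.

In the second part we treat the isoperimetric problem for entropy. The \emph{entropy} and the \emph{Fisher information} of a probability density $f$ with $\sqrt f\in H^1(M)$ are
\[
\Ent(f):=-\int_Mf\log f,\qquad \J(f):=4\int_M\abs{\nabla\sqrt f}^2.
\]
They replace $\log\Vol$ and $(\Per/\Vol)^2$. In $\R^n$, the minimizers of $\J$ at given entropy are the isotropic Gaussians \cite{Stam,Carlen}. In $M$ we construct one $K$-invariant log-concave critical point, and use its derivatives along Killing fields to vary an arbitrary minimizer. The sum of the second variations is then minus the integral of a square, whatever the root system. The computation is a nonlinear relative of the Bochner argument of Barthe and Klartag \cite{BK}. Finally we pass from entropy back to perimeter, with a loss that tends to zero with the dimension.

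\subsection{Main results}
Sets are identified when they differ by a null set.

\begin{theorem}\label{thm:exact}
Let $M$ be $\operatorname{SL}(3,\mathbb H)/\operatorname{Sp}(3)$ or $\operatorname E_{6(-26)}/\operatorname F_4$. Every isoperimetric region in $M$, of any volume, is convex, has smooth boundary, and is $K$-invariant after an isometry.
\end{theorem}

The next result is uniform in the rank and in the volume.

\begin{theorem}\label{thm:all}
There is a universal constant $C$ with the following property. For every irreducible symmetric space $M=G/K$ of non-compact type and dimension $n$, and every $v>0$, there is a $K$-invariant convex body $\Omega\subset M$ of volume $v$ such that
\[
\Per(\Omega)\leq\Bigl(1+\frac C{\sqrt n}\Bigr)I_M(v).
\]
\end{theorem}

We deduce it from the following sharp inequality. It answers the entropic versions of all three questions above: invariance, uniqueness and convexity.

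\begin{theorem}\label{thm:entropy}
Let $M=G/K$ be any symmetric space of non-compact type and let $s\in\R$. There is a positive, real analytic, $K$-invariant and log-concave probability density $F$ with $\Ent(F)=s$ such that
\[
\J(f)\geq\J(F)\qquad\text{whenever }\Ent(f)\leq s.
\]
Equality holds if and only if $f=F\circ g$ for some $g\in G$.
\end{theorem}

\begin{remark}
We do not prove exact invariance of isoperimetric regions in the other irreducible spaces of higher rank. We also do not prove that the regions in Theorem \ref{thm:exact} are determined by their volume.
\end{remark}

\section{Preliminaries}
Our references for symmetric spaces are \cite{Eberlein,Helgason,Helgason2}. Convexity and log-concavity are meant along geodesics, and $r:=\dist(o,\cdot)$.

\subsection{Roots and polar coordinates}
Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, with involution $\theta$. The metric on $\fp=T_oM$ extends to an invariant bilinear form $B$ on $\fg$, and $\inn{X,Y}:=-B(X,\theta Y)$ is an inner product. Fix a maximal abelian subspace $\fa\subset\fp$ and an open Weyl chamber $\fa^+$. We identify roots $\alpha$ with vectors in $\fa$, and write $m_\alpha=\dim\fg_\alpha$. For $X\in\fg$ put
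\[
X^\fk:=\frac{X+\theta X}{\sqrt2},\qquad X^\fp:=\frac{X-\theta X}{\sqrt2}.
\]
These maps send $\fg_\alpha$ isometrically onto subspaces $\fk_\alpha=\fk_{-\alpha}$ and $\fp_\alpha=\fp_{-\alpha}$. We have orthogonal splittings $\fk=\fm\oplus\bigoplus_{\alpha>0}\fk_\alpha$ and $\fp=\fa\oplus\bigoplus_{\alpha>0}\fp_\alpha$, where $\fm$ is the centralizer of $\fa$ in $\fk$.

The map $(k,H)\mapsto k\exp(H)o$ is a submersion of $K\times\fa^+$ onto an open set $M_{\rm reg}$, whose complement has codimension at least two. Up to a constant, it pushes $\delta(H)\,dk\,dH$ forward to the Riemannian volume, where
\[
\delta(H):=\prod_{\alpha>0}\sinh^{m_\alpha}\alpha(H)
\]
is log-concave on $\fa^+$. We regard elements of $\fk$ as left invariant fields on $K$. The inverse metric of $M$ is the image of
\begin{equation}\label{eq:cometric}
\sum_Va_V\,V\otimes V.
\end{equation}
Here $V$ runs over orthonormal coordinate fields on $\fa$, with $a_V=1$, and over orthonormal bases of the spaces $\fk_\alpha$, with $a_V=\sinh^{-2}\alpha(H)$.

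Let $\xi^*$ be the Killing field generated by $\xi\in\fg$, and fix an orthonormal basis $\xi_1,\dots,\xi_n$ of $\fp$. For $\xi\in\fp$ and $N\in\fa$, the inner product of $\xi^*$ with the coordinate field $\partial_N$ is
\begin{equation}\label{eq:killing}
\inn{\xi^*,\partial_N}=\inn{\xi,\Ad(k)N}.
\end{equation}
The Laplacian is the Casimir operator of $\fg$. Hence every smooth $K$-invariant function $\Phi$ satisfies
\begin{equation}\label{eq:casimir}
\sum_i(\xi_i^*\Phi)^2=\abs{\nabla\Phi}^2,\qquad\sum_i\xi_i^*\xi_i^*\Phi=\Delta\Phi .
\end{equation}

\begin{lemma}[Choice of the center]\label{lem:center}
Let $\Psi$ be a smooth function tending to $+\infty$ at infinity, with $\Psi$ and $\nabla\Psi$ of polynomial growth. Let $f\geq0$ satisfy $0<\int e^{jr}f<\infty$ for all $j$. After replacing $f$ by $f\circ g^{-1}$ for a suitable $g\in G$, we have $\int(\xi^*\Psi)f=0$ for all $\xi\in\fg$.
\end{lemma}
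\begin{proof}
The function $g\mapsto\int\Psi(gx)f(x)\,dx$ is $C^1$, and it tends to $+\infty$ at infinity by Fatou's lemma. Differentiate it at a minimum point.
\end{proof}

\subsection{Isoperimetric regions}\label{sec:regions}
We use the following standard facts \cite{Morgan1,Morgan2,Ritore}. Isoperimetric regions exist for all volumes. Each has a bounded open representative $E$ with $\Per(E,B(x,s))\leq C_Es^{n-1}$ for $s\leq1$. Outside a closed set of Hausdorff dimension at most $n-8$, the boundary is smooth, with constant mean curvature $\Lambda$ (the sum of the principal curvatures for the outer normal $\nu$). A boundary point is regular if a tangent cone to $\partial E$ there lies in a half-space.

If $E_t$ is the image of $E$ under the flow of a smooth vector field $Y$, the second order Lagrange condition reads
\begin{equation}\label{eq:stable}
\int_E\diva Y=0\quad\Longrightarrow\quad\frac{d^2}{dt^2}\Big|_{t=0}\bigl(\Per(E_t)-\Lambda\Vol(E_t)\bigr)\geq0.
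\end{equation}
In particular, Lipschitz functions $\varphi$ with zero mean and compact support in the regular part of $\partial E$ satisfy
\begin{equation}\label{eq:jacobi}
Q(\varphi):=\int_{\partial E}\abs{\nabla\varphi}^2-\bigl(\abs{\mathrm{I\!I}}^2+\Ric(\nu,\nu)\bigr)\varphi^2\geq0.
\end{equation}
The profile $I_M$ is non-decreasing, because intersecting a set with a ball does not increase its perimeter.

\section{Symmetry and convexity of isoperimetric regions}
In this section we prove Theorem \ref{thm:exact}. We first compute a sum of second variations in an arbitrary symmetric space. We then determine its sign for the root system $A_2$, which gives invariance. Convexity follows from a study of the generating curve.

\subsection{Deformations along the orbits}
For $z,\xi\in\fp$, the vector $\tanh(\ad z)\xi$ lies in $\fk$ and depends smoothly on $z$. Define a smooth vector field and a smooth function on $M$ by
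\[
Y_\xi(x):=\bigl(\tanh(\ad z)\xi\bigr)^*(x),\qquad\Psi(x):=\tfrac12\operatorname{tr}\log\cosh(\ad z),\qquad x=\exp(z)o.
\]
In polar coordinates, $\Psi=\sum_{\alpha>0}m_\alpha\log\cosh\alpha(H)$. Let $T:=\tanh(\ad H):\fp\to\fk$. Then $T\fa=0$, and $TX^\fp=\tanh\alpha(H)\,X^\fk$ for $X\in\fg_\alpha$ and every root $\alpha$, positive or negative. For $V$ as in \eqref{eq:cometric}, define $S_V:\fp\to\fk$ by
\[
S_V:=\partial_VT\quad\text{if }V\in\fa,\qquad S_V:=\ad(V)T-T\ad(V)\quad\text{if }V\in\fk.
\]
Sums over $p$ will run over an orthonormal basis of $\fp$.

\begin{lemma}\label{lem:trace}
We have $\diva Y_\xi=\xi^*\Psi$. Let $\nu$ be a unit covector at $k\exp(H)o\in M_{\rm reg}$. Pull it back to $K\times\fa^+$, and let $w\in\fk$ represent its restriction to $\fk$, so that $w\perp\fm$. Let $j_i(t)$ be the Jacobian of the flow of $Y_{\xi_i}$ at this point, and $A_i(t)$ its Jacobian on the hyperplane $\ker\nu$. Then $\sum_ij_i''(0)=0$ and
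\begin{equation}\label{eq:D}
\sum_iA_i''(0)\leq D:=\sum_Va_V\Bigl(\abs{S_V^*w}^2-\nu(V)\sum_p\inn{[Tp,S_Vp],w}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Put $f_p(k):=\inn{\xi,\Ad(k)p}$, so that $Vf_p=f_{[V,p]}$ for $V\in\fk$. To a linear map $S=S(H):\fp\to\fk$ associate the field $Y^S:=\sum_pf_p\,Sp$ on $K\times\fa^+$ and the vector $d_S:=\sum_p[Sp,p]\in\fp$. The field $Y:=Y^T$ projects to $Y_\xi$, and
\[
\diva Y^S=f_{d_S},\qquad[V,Y]=Y^{S_V}.
\]
For a unit vector $X\in\fg_\alpha$ we have $[X^\fk,X^\fp]=\alpha$. Hence $d_T=\sum_{\alpha>0}m_\alpha\tanh\alpha(H)\,\alpha$ is the gradient of $\Psi$ on $\fa$, and \eqref{eq:killing} gives $\diva Y_\xi=\xi^*\Psi$.

Write $\sum_\xi$ for the sum over $\xi=\xi_1,\dots,\xi_n$. Then $\sum_\xi f_pf_{p'}=\inn{p,p'}$, so
\begin{equation}\label{eq:drift}
\sum_\xi(\diva Y)Y=Td_T=0.
\end{equation}
Since $j''(0)=\diva((\diva Y)Y)$, this proves $\sum_ij_i''(0)=0$. For $S=S_V$ we get in the same way
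\begin{equation}\label{eq:brackets}
\sum_\xi(\diva Y)Y^S=Sd_T,\qquad\sum_\xi[Y,Y^S]=\sum_p[Tp,Sp]-Sd_T+Td_S .
\end{equation}
Taking the bracket of $V$ with \eqref{eq:drift} gives $Sd_T+Td_S=0$.

Let $\gamma(t)$ be the pullback of the inverse metric under the flow, evaluated on $\nu$. Then $A=j\sqrt\gamma\leq\frac12(j+j\gamma)$, with equality at $t=0$. Hence $A''(0)\leq\frac12j''(0)+\frac12(j\gamma)''(0)$. The weights $a_V$ are constant along $Y$. Taking two Lie derivatives of the tensor product of \eqref{eq:cometric} with the volume form, we find
\[
\tfrac12(j\gamma)''(0)=\tfrac12j''(0)+\sum_Va_V\Bigl(\nu(Y^{S_V})^2-\nu(V)\,\nu\bigl([Y,Y^{S_V}]+2(\diva Y)Y^{S_V}\bigr)\Bigr).
\]
Now sum over $\xi$, and use $\sum_\xi\nu(Y^S)^2=\abs{S^*w}^2$, Equation \eqref{eq:brackets} and $Sd_T+Td_S=0$.
\end{proof}

\subsection{Invariance}
For the rest of the section $M$ is as in Theorem \ref{thm:exact}. Its root system is $A_2$, all multiplicities equal $m\in\{4,8\}$, and $n=3m+2$. Let $\alpha_1,\alpha_2$ be the simple roots and $\alpha_3:=-\alpha_1-\alpha_2$. Scale the metric so that $\abs{\alpha_j}^2=4$ and $\inn{\alpha_i,\alpha_j}=-2$ for $i\neq j$. Set
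\[
t_j:=\tanh\alpha_j(H),\qquad y_j:=1-t_j^2\in(0,1),\qquad a_j:=\sinh^{-2}\alpha_j(H).
\]
Write $\fk_j:=\fk_{\alpha_j}$, and let $w_j$ be the component of $w$ in $\fk_j$. Below, $\{i,j,l\}=\{1,2,3\}$.

\begin{lemma}\label{lem:sign}
We have $D=-\sum_jc_j\abs{w_j}^2$, where
\[
c_j=y_j(3m-8-4y_j)+my_j(1-y_i)(1-y_l)+m(1-y_j)y_iy_l>0 .
\]
\end{lemma}
\begin{proof}
We need two facts about brackets. Let $X\in\fg_{\alpha_i}$ and $Z\in\fg_{\alpha_j}$ be unit vectors. Since $\alpha_i-\alpha_j$ is not a root and $[\theta Z,Z]=\alpha_j$, we have $\abs{[Z,X]}^2=-\inn{[[\theta Z,Z],X],X}=2$. Moreover
\begin{equation}\label{eq:structure}
[Z^\fk,X^\fk]=\tfrac1{\sqrt2}[Z,X]^\fk,\qquad[Z^\fk,X^\fp]=\tfrac1{\sqrt2}[Z,X]^\fp,\qquad[Z,X]\in\fg_{-\alpha_l}.
\end{equation}
Thus, for a unit vector $V\in\fk_j$, the skew map $\ad V$ interchanges $\fk_i$ and $\fk_l$ isometrically, and $(\ad V)^2=-1$ on both.

Next let $X,Z\in\fg_{\alpha_j}$. Then $[Z^\fk,X^\fp]\in\fa$ and $[Z^\fk,X^\fk]=-[Z^\fp,X^\fp]\in\fm$. The subspace $\R\alpha_j\oplus\fp_{\alpha_j}$ is tangent to a totally geodesic real hyperbolic space of curvature $-4$. Hence $\abs{[U,V]}^2=4\abs{U\wedge V}^2$ on $\fk_j$, and $\sum_U[U,[V,U]]=4(m-1)V$ when $U$ runs over an orthonormal basis of $\fk_j$.

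Fix a unit vector $V\in\fk_j$. By these relations, $S_V$ acts as follows:
\begin{align*}
S_VN&=t_j\alpha_j(N)V&&\text{for }N\in\fa,\\
S_VX^\fp&=t_j[V,X^\fk]\in\fm&&\text{for }X\in\fg_{\alpha_j},\\
S_VX^\fp&=(t_i+t_l)[V,X^\fk]&&\text{for }X\in\fg_{\alpha_i}\oplus\fg_{\alpha_l}.
\end{align*}
Since $w\perp\fm$, it follows that
\begin{align*}
\abs{S_V^*w}^2&=4t_j^2\inn{V,w}^2+(t_i+t_l)^2\bigl(\abs{w_i}^2+\abs{w_l}^2\bigr),\\
\sum_p[Tp,S_Vp]&=\bigl(4(m-1)t_j^2+m(t_i+t_l)^2\bigr)V.
\end{align*}
For $V\in\fa$ the vectors $Tp$ and $S_Vp$ are parallel in a basis adapted to the root spaces, so these directions contribute $4\sum_jy_j^2\abs{w_j}^2$ to $D$. Finally, $a_jt_j^2=y_j$, and the addition formula gives $a_j(t_i+t_l)^2=y_iy_l$. The coefficient of $\abs{w_j}^2$ in \eqref{eq:D} is therefore
\[
4y_j^2-4(m-2)y_j+m(y_jy_i+y_jy_l-y_iy_l)=-c_j.
\]
As $m\geq4$ and $0<y_1,y_2,y_3<1$, each of the three terms of $c_j$ is positive.
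\end{proof}

\begin{proposition}\label{prop:invariance}
Every isoperimetric region $E\subset M$ is $K$-invariant after an isometry.
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:center} and \ref{lem:trace} we may assume that $\int_E\diva Y_{\xi_i}=0$ for all $i$. Sum \eqref{eq:stable} over these fields. The volume terms cancel, and $M\setminus M_{\rm reg}$ carries no perimeter. The area formula and Lemmas \ref{lem:trace} and \ref{lem:sign} give
\[
0\leq\int_{\partial^*E}\sum_iA_i''(0)\leq-\int_{\partial^*E}\sum_jc_j\abs{w_j}^2 .
\]
So $w=0$ almost everywhere on the reduced boundary $\partial^*E$. That is, $\inn{\zeta^*,\nu}=0$ for all $\zeta\in\fk$. Hence $\zeta^*\chi_E=0$ as a distribution. Since $K$ is connected, $E$ is $K$-invariant.
\end{proof}

\subsection{Convexity}
Let $E$ be a $K$-invariant isoperimetric region. The singular set of $\partial E$ is invariant, and it is too small to contain an orbit of dimension $n-2$. Thus
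\[
\Gamma:=\{H\in\fa^+:\exp(H)o\in\partial E\}
\]
is a bounded smooth curve, properly embedded in $\fa^+$ and possibly disconnected. Let $N:\Gamma\to\fa$ be its outer unit normal.

\begin{lemma}\label{lem:normal}
At every point of $\Gamma$, either $N$ or $-N$ belongs to $\overline{\fa^+}$.
\end{lemma}
\begin{proof}
For a compactly supported Lipschitz map $X:\Gamma\to\fa$, the functions $\inn{\xi_i,\Ad(k)X}$ have zero mean on $\partial E$. By \eqref{eq:jacobi} and \eqref{eq:cometric},
\[
\mathcal Q(X):=\int_{\partial E}\abs{X'}^2+m\sum_ja_j\alpha_j(X)^2-\bigl(\abs{\mathrm{I\!I}}^2+\Ric(\nu,\nu)\bigr)\abs X^2\geq0 .
\]
By \eqref{eq:killing}, the functions corresponding to $X=N$ are the Jacobi fields $\inn{\xi_i^*,\nu}$. So $\mathcal Q(\chi N)=\int_{\partial E}\abs{\nabla\chi}^2$ for every cutoff $\chi$ on $\Gamma$. A bounded part of $M\setminus M_{\rm reg}$ is covered by $O(\varepsilon^{-(n-m-1)})$ balls of radius $\varepsilon$, so its $\varepsilon$-neighborhood carries perimeter $O(\varepsilon^m)$. As $m>2$, we can choose $\chi\uparrow1$ with $\mathcal Q(\chi N)\to0$.

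Let $N_+$ be the nearest point projection of $N$ onto $\overline{\fa^+}$, and $N_-:=N-N_+$. This projection is an orthogonal linear projection on each of four sectors. Hence $N_+,N_+'$ are orthogonal to $N_-,N_-'$ almost everywhere, and
\[
\mathcal Q(\chi N)=\mathcal Q(\chi N_+)+\mathcal Q(\chi N_-)+2m\int_{\partial E}\chi^2\sum_ja_j\alpha_j(N_+)\alpha_j(N_-).
\]
Suppose $N_+$ and $N_-$ are both non-zero at a point. Up to exchanging the simple roots, $\alpha_1(N_+)=0<\alpha_2(N_+)$ and $N_-=-t\alpha_1$ with $t>0$. The last sum is then $2t(a_2-a_3)\alpha_2(N_+)>0$. Letting $\chi\uparrow1$ shows that this never happens. So $N$ lies in $\overline{\fa^+}$ or in its polar cone, and the same holds for $-N$. The polar cone contains no line, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
By Proposition \ref{prop:invariance} we may assume that $E$ is $K$-invariant. Write unit vectors of $\fa$ as $e(\vartheta)$, with $\alpha_1(e(\vartheta))=2\sin\vartheta$ and $\alpha_2(e(\vartheta))=2\sin(\frac\pi3-\vartheta)$. By Lemma \ref{lem:normal}, each component of $\Gamma$ has a normal $e(\vartheta)$ with $0\leq\vartheta\leq\frac\pi3$. Parametrize it with unit tangent $\tau=e(\vartheta+\frac\pi2)$. Then $\alpha_1(\tau)\geq1$ and $\alpha_2(\tau)\leq-1$. So the component is an arc of finite length from the wall $\alpha_1=0$ to the wall $\alpha_2=0$, and it crosses the bisector of the chamber exactly once.

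The outermost arc bounds a $K$-invariant set containing $E$. If there were a second arc, this set would have strictly smaller perimeter than $E$, against the monotonicity of $I_M$. So $\Gamma$ is a single arc, and $N=e(\vartheta)$.

The mean curvature equation is $\vartheta'+m\sum_j\alpha_j(N)\coth\alpha_j=\Lambda$. It shows that $\delta\vartheta'\to0$ at both ends of $\Gamma$. Differentiating it, and using $\sum_j\alpha_j(\tau)\alpha_j(N)=0$, we obtain
\[
(\delta\vartheta')'=m\delta\sum_ja_j\alpha_j(\tau)\alpha_j(N)=2m\delta\Bigl((a_1-a_3)\sin2\vartheta-(a_2-a_3)\sin\bigl(\tfrac{2\pi}3-2\vartheta\bigr)\Bigr).
\]
Suppose that $\vartheta'<0$ on a maximal open interval. On this interval $(\delta\vartheta')'$ has the sign of
\[
q-\frac{1+\sqrt3\cot2\vartheta}2,\qquad q:=\frac{a_1-a_3}{a_2-a_3}=\frac{\sinh^3\alpha_2\,\sinh(2\alpha_1+\alpha_2)}{\sinh^3\alpha_1\,\sinh(\alpha_1+2\alpha_2)}.
\]
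Logarithmic differentiation shows that $q$ decreases in $\alpha_1$ and increases in $\alpha_2$. So the expression on the left strictly decreases along the interval. But $\delta\vartheta'$ is negative there and tends to zero at both ends, so its derivative must be negative at some point and positive at a later one. This contradiction gives $\vartheta'\geq0$.

The part of $\fa^+$ cut off by $\Gamma$ is therefore convex. Hence $\overline E$ is an intersection of sublevel sets of functions $k\exp(H)o\mapsto\inn{\lambda,H}$, where $\lambda,H\in\overline{\fa^+}$. By Kostant's convexity theorem \cite{Kostant}, for $\abs\lambda=1$ such a function is a supremum of Busemann functions, so it is convex. Thus $E$ is convex. All tangent cones to $\partial E$ then lie in half-spaces, and $\partial E$ is smooth.
\end{proof}

\section{The isoperimetric problem for entropy}
Now $M$ is any symmetric space of non-compact type. Put $\ell(s):=-s^2\log s^2$, and for $c>0$ define
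\[
\W_c(u):=4\int\abs{\nabla u}^2+2c\int\ell(u),\qquad\mu(c):=\inf\{\W_c(u):0\leq u\in H^1,\ \norm u_2=1\}.
\]
If $\norm u_2=1$, then $\W_c(u)=\J(u^2)+2c\Ent(u^2)$. Let $\Cl$ be the class of non-zero, $K$-invariant, log-concave functions $M\to[0,\infty)$ in $H^1$, and let $\mu_0(c)$ be the same infimum taken over $\Cl$. We show that both infima are attained, then that a minimizer in $\Cl$ is a free critical point, and finally that every free minimizer is a translate of it.

\subsection{Existence and decay}
\begin{lemma}\label{lem:existence}
Both $\mu(c)$ and $\mu_0(c)$ are finite and attained. A sequence of $K$-invariant functions $u\geq0$ with $\norm u_{H^1}$ and $\int\abs{\ell(u)}$ bounded is precompact in $L^2$.
\end{lemma}
\begin{proof}
We use concentration-compactness \cite{Lions}. Fix a subcritical Sobolev exponent $q>2$. If $\norm u_2=1$, the Jensen and Sobolev inequalities give
\begin{equation}\label{eq:jensen}
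\int\ell(u)_-\leq C\log(2+\norm{\nabla u}_2).
\end{equation}
So the infima are finite, and minimizing sequences have $\norm u_{H^1}$ and $\int\abs{\ell(u)}$ bounded. Under such bounds, for any measurable $O\subset M$ and $0<\varepsilon<1$,
\begin{equation}\label{eq:lions}
\int_Ou^2\leq\frac C{\abs{\log\varepsilon}}+\varepsilon^{2-q}\int_Ou^q\leq\frac C{\abs{\log\varepsilon}}+C\varepsilon^{2-q}\sup_{x\in O}\norm u_{L^q(B(x,1))}^{q-2}.
\end{equation}
The second step uses a cover by unit balls with bounded overlap. If such a sequence converges in $L^2$, it converges in $L^q$, and both terms of $\W_c$ are lower semicontinuous along it.

The orbit $Kx$ is connected and has diameter at least $r(x)$. So the number of disjoint unit balls centered on it tends to infinity with $r(x)$. For $K$-invariant functions the supremum in \eqref{eq:lions} over $O=\{r>R\}$ therefore tends to zero uniformly as $R\to\infty$, which gives precompactness. If $u_j\in\Cl$ converge almost everywhere to a non-zero limit in $H^1$, then $\liminf u_j$ is $K$-invariant and log-concave. It is finite everywhere, since otherwise it would be infinite on a set of positive measure. Hence $\mu_0(c)$ is attained.

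Let $u_j$ be minimizing for $\mu=\mu(c)$. By \eqref{eq:lions} with $O=M$, after isometries a subsequence has a weak limit $u$ with $a:=\norm u_2^2>0$. Choose $\chi,\tilde\chi\geq0$ with $\chi^2+\tilde\chi^2=1$ and bounded gradients, such that $\chi=1$ on $\{r\leq R\}$ and $\chi=0$ on $\{r\geq R+1\}$. Then
\[
\W_c(\chi u_j)+\W_c(\tilde\chi u_j)\leq\W_c(u_j)+C\int_{\{R<r<R+1\}}u_j^2 .
\]
By scaling, $\W_c(\varphi)\geq\mu b-2cb\log b$ when $\norm\varphi_2^2=b$. Letting $j\to\infty$ and then $R\to\infty$ gives $a\log a+(1-a)\log(1-a)\geq0$. So $a=1$, and $u$ is a minimizer.
\end{proof}

A minimizer for $\mu=\mu(c)$ solves
\begin{equation}\label{eq:EL}
-4\Delta u=2cu\log u^2+\mu u.
\end{equation}

\begin{lemma}\label{lem:decay}
Let $0\leq u\in H^1$ be a non-zero weak solution of \eqref{eq:EL} for some $\mu\in\R$. Then $u$ is positive and real analytic, $u+\abs{\nabla u}\leq C_je^{-jr}$ for every $j$, and $-\log u\leq C(1+r^2)$.
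\end{lemma}
\begin{proof}
Write the equation as $\Delta u=b(u)$, with $b(s)=-(c\log s+\mu/4)s$. This nonlinearity is subcritical, so local elliptic estimates show that $u\in C^2$ and that $u\to0$ at infinity. Since $b$ increases near $0$ and $\int_0(sb(s))^{-1/2}ds=\infty$, the strong maximum principle of \cite{Vazquez} gives $u>0$. Hence $u$ is analytic.

Outside a compact set $\Delta u\geq j^2u$, while $\Delta e^{-jr}\leq j^2e^{-jr}$. Comparison and interior gradient estimates give the upper bound. For the lower bound, fix $R\geq1$ such that on $\{r\geq R\}$ the values of $u$ lie in an interval $(0,s_0]$ where $b$ increases. For large $A$, the function $\varphi=e^{-Ar^2}$ satisfies $\Delta\varphi\geq b(\varphi)$ there, and $\varphi\leq u$ on $\{r=R\}$. Comparison gives $\varphi\leq u$ on $\{r\geq R\}$.
\end{proof}

\subsection{A log-concave critical point}
On curved spaces the heat flow does not preserve log-concavity in general; see \cite{ITT} for the Dirichlet problem. It does so for $K$-invariant functions. The proof combines Korevaar's concavity function \cite{Korevaar} with \eqref{eq:casimir}.

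\begin{lemma}\label{lem:heat}
If $u\geq0$ is bounded, $K$-invariant and log-concave, then so is $e^{t\Delta}u$.
\end{lemma}
\begin{proof}
Write $u=e^{-\Phi}$, and assume $u\neq0$. The distance on $M$ is jointly convex. So the functions $\inf_y(\Phi(y)+L\dist(\cdot,y))$ are convex, $K$-invariant and $L$-Lipschitz, and they increase to $\Phi$ almost everywhere as $L\to\infty$. We may thus assume that $\Phi$ is $L$-Lipschitz.

Convolution of $K$-biinvariant functions on $G$ is commutative. Hence $e^{t\Delta}u$ is an average of the functions $u\circ g$, $g\in G$, and $\Phi_t:=-\log e^{t\Delta}u$ is $L$-Lipschitz. It solves $\partial_t\Phi_t=\Delta\Phi_t-\abs{\nabla\Phi_t}^2$.

Let $\psi:=1+r^2$, so that $\abs{\nabla\psi}\leq\psi$ and $\Delta\psi\leq A_0\psi$ for some $A_0$. Let $z$ be the midpoint of $x$ and $y$. For $\varepsilon>0$ and $A>A_0+2L$ consider
\[
\Theta(x,y,t):=\Phi_t(x)+\Phi_t(y)-2\Phi_t(z)+\varepsilon e^{At}\bigl(\psi(x)+\psi(y)\bigr).
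\]
This function is positive at $t=0$, and it tends to $+\infty$ at spatial infinity, locally uniformly in $t$. Suppose it vanishes for a first time at $(x,y,t)$. The midpoint commutes with isometries. Differentiating twice along $(\exp(s\xi_i)x,\exp(s\xi_i)y)$ and using \eqref{eq:casimir}, we get
\[
\Delta\Phi_t(x)+\Delta\Phi_t(y)-2\Delta\Phi_t(z)\geq-A_0\varepsilon e^{At}\bigl(\psi(x)+\psi(y)\bigr).
\]
The midpoint is $\frac12$-Lipschitz in $x$, so $\nabla_x\Theta=0$ gives $\abs{\nabla\Phi_t(x)}\leq\abs{\nabla\Phi_t(z)}+\varepsilon e^{At}\psi(x)$. Therefore $\abs{\nabla\Phi_t(x)}^2-\abs{\nabla\Phi_t(z)}^2\leq2L\varepsilon e^{At}\psi(x)$, and likewise for $y$. Together these inequalities give $\partial_t\Theta>0$, which is impossible at a first zero. So $\Theta>0$, and we let $\varepsilon\to0$.
\end{proof}

\begin{proposition}\label{prop:model}
A minimizer $U$ for $\mu_0=\mu_0(c)$ solves \eqref{eq:EL} with $\mu=\mu_0$.
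\end{proposition}
\begin{proof}
Averaging $\log U$ over a Weyl group orbit gives $U\leq U(o)$. The function $U^2\delta$ is log-concave and integrable on $\fa^+$, so it decays exponentially. Since $\delta$ grows at most exponentially, $U\in L^{q'}$ for some $1<q'<2$. In particular $U\log U\in L^2$. The functional
\[
\mathcal E(u):=\W_c(u)+2c\norm u_2^2\log\norm u_2^2-\mu_0\norm u_2^2
\]
is non-negative on $\Cl$ and vanishes at $U$. Let $P:=2cU\log U^2+\mu_0U\in L^2$. We use two one-sided variations in $\Cl$.

The first is $u_t=e^{t\Delta}U$, allowed by Lemma \ref{lem:heat}. Put $D_t:=(u_t-U)/t$. Then
\[
\norm{\nabla U}_2^2-\norm{\nabla u_t}_2^2=2\int_0^t\norm{\Delta u_s}_2^2\,ds\geq2t\norm{D_t}_2^2.
\]
On $(0,U(o)]$ the function $\ell''$ is bounded below and $\ell'(s)^2\leq Cs^{q'}$. Hence $\ell(u_t)-\ell(U)\leq t\ell'(u_t)D_t+Ct^2D_t^2$, and $\ell'(u_t)\to\ell'(U)$ in $L^2$. It follows that
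\[
0\leq t^{-1}\mathcal E(u_t)\leq-(8-Ct)\norm{D_t}_2^2-2\inn{P+o(1),D_t}_{L^2},
\]
where $o(1)\to0$ in $L^2$ as $t\to0$. So $D_t$ is bounded in $L^2$. Thus $\Delta U\in L^2$ and $D_t\to\Delta U$. With $R:=-4\Delta U-P$ we obtain $\inn{R,\Delta U}_{L^2}\geq0$.

The second variation is $U^{1+t}$, $t\geq0$. By monotone convergence, the right derivative of its Dirichlet integral at $t=0$ is
\[
2\int(1+\log U)\abs{\nabla U}^2=-2\inn{\Delta U,U\log U}_{L^2}.
\]
The equality follows by testing $\Delta U$ against $U\log\max(U,\varepsilon)$ and letting $\varepsilon\to0$. The other terms of $\mathcal E$ are differentiated by dominated convergence, and we get $\inn{R,U\log U}_{L^2}\geq0$.

Finally, $\inn{R,U}_{L^2}=\W_c(U)-\mu_0=0$. Therefore
\[
\norm R_2^2=-4\inn{R,\Delta U}_{L^2}-4c\inn{R,U\log U}_{L^2}\leq0.\qedhere
\]
\end{proof}

Write $U^2=e^{-\Phi}$. Then $\Phi$ is convex, $K$-invariant, analytic and proper, and
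\begin{equation}\label{eq:Phi}
\Delta\Phi-\tfrac12\abs{\nabla\Phi}^2+c\Phi=\tfrac12\mu_0 .
\end{equation}
By Lemma \ref{lem:decay}, $\Phi$ has polynomial growth. Convexity gives the same for $\nabla\Phi$. Equation \eqref{eq:Phi} then gives it for $\Delta\Phi$, and hence for $\nabla^2\Phi\geq0$.

The Hessian of $\Phi$ is positive definite on a dense open set. Indeed, for small $\varepsilon>0$ the function $\Phi-\varepsilon r^2$ has an interior minimum in a large ball. At that point $\nabla^2\Phi>0$, and $\det\nabla^2\Phi$ is analytic.

\subsection{Uniqueness}
\begin{proposition}\label{prop:unique}
Every minimizer $u$ for $\mu(c)$ equals $U\circ g$ for some $g\in G$. In particular $\mu_0(c)=\mu(c)$.
\end{proposition}
\begin{proof}
Let $f=u^2$. Lemma \ref{lem:decay} and the growth bounds on $\Phi$ justify the integrations by parts below, since Killing fields and their derivatives grow at most exponentially.

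By \eqref{eq:EL}, the inequality $\W_c(\varphi u/\norm{\varphi u}_2)\geq\mu(c)$ reads
\[
2\int\abs{\nabla\varphi}^2f\geq c\int\varphi^2\log\frac{\varphi^2}{\int\varphi^2f}\,f.
\]
Expanding to second order around $\varphi=1$, and using cutoffs, we get
\begin{equation}\label{eq:poincare}
\int\abs{\nabla\varphi}^2f\geq c\int\varphi^2f\qquad\text{if }\varphi,\nabla\varphi\in L^2(f)\text{ and }\int\varphi f=0 .
\end{equation}
By Lemma \ref{lem:center}, after translating $u$ the functions $\Phi_i:=\xi_i^*\Phi$ satisfy $\int\Phi_if=0$. Applying $\xi_i^*$ to \eqref{eq:Phi} gives $\Delta\Phi_i+c\Phi_i=\inn{\nabla\Phi,\nabla\Phi_i}$. By \eqref{eq:casimir}, $\sum_i\Phi_i\,d\Phi_i=\nabla^2\Phi(\nabla\Phi,\cdot)$. Hence
\begin{equation}\label{eq:second}
0\leq\sum_i\int\bigl(\abs{\nabla\Phi_i}^2-c\Phi_i^2\bigr)f=-\int\nabla^2\Phi(\nabla\Phi,\nabla f+f\nabla\Phi).
\end{equation}

Next, for a vector field $Z$, multiply \eqref{eq:EL} by $u^{-1}\diva(fZ)=2\inn{Z,\nabla u}+u\diva Z$ and integrate. This gives
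\[
\int4\inn{\nabla_{\nabla u}Z,\nabla u}+\inn{\nabla f,\nabla\diva Z+cZ}=0.
\]
Take $Z=\nabla\Phi$. By \eqref{eq:Phi} we have $\nabla\Delta\Phi+c\nabla\Phi=\nabla_{\nabla\Phi}\nabla\Phi$, so
\begin{equation}\label{eq:first}
\int4\nabla^2\Phi(\nabla u,\nabla u)+\nabla^2\Phi(\nabla\Phi,\nabla f)=0.
\end{equation}
Subtracting \eqref{eq:first} from \eqref{eq:second} completes the square:
\[
0\leq-\int\nabla^2\Phi\bigl(2\nabla u+u\nabla\Phi,\ 2\nabla u+u\nabla\Phi\bigr).
\]
The Hessian is non-negative, and positive definite on a dense set. So $\nabla(ue^{\Phi/2})=0$, and $u=U$ by normalization.
\end{proof}

A proper, analytic, convex function has only one minimum point, which for $\Phi$ must be $o$. So $U$ is the only $K$-invariant minimizer. We write $F_c:=U^2$.

\begin{lemma}\label{lem:range}
The quantities $\J(F_c)$ and $\Ent(F_c)$ are continuous in $c$. As $c\to0$ we have $\Ent(F_c)\to+\infty$. As $c\to\infty$ we have $\Ent(F_c)\to-\infty$, and eventually $\J(F_c)\leq2c\abs{\Ent(F_c)}$.
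\end{lemma}
\begin{proof}
The function $\mu$ is concave, hence continuous. If $c_j\to c>0$, then by \eqref{eq:jensen} the functions $\sqrt{F_{c_j}}$ satisfy the bounds of Lemma \ref{lem:existence} and form a minimizing sequence for $\mu(c)$. By uniqueness they converge to $\sqrt{F_c}$ in $L^2$. Both $\J$ and $\Ent$ are lower semicontinuous and $\J+2c\Ent$ converges, so each of them converges.

Let $\lambda_0$ be the bottom of the spectrum of $-\Delta$. Then $\limsup_{c\to0}\mu(c)\leq4\lambda_0$, and \eqref{eq:jensen} gives $\J(F_c)\to4\lambda_0$. If $\Ent(F_c)$ were bounded above along a sequence $c\to0$, Lemma \ref{lem:existence} would give an $L^2$-eigenfunction for $\lambda_0$. Such a ground state is unique and positive, hence $G$-invariant and constant. This is impossible.

Finally, $\Ent$ is unbounded below, so $\mu(c)/c\to-\infty$ as $c\to\infty$. The last claims follow from $\J(F_c)+2c\Ent(F_c)=\mu(c)$.
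\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
By Lemma \ref{lem:range} there is $c>0$ with $\Ent(F_c)=s$. If $\Ent(f)\leq s$, then $\J(f)\geq\mu(c)-2c\Ent(f)\geq\J(F_c)$. In case of equality $\sqrt f$ is a minimizer for $\mu(c)$, and Proposition \ref{prop:unique} applies.
\end{proof}

\section{Almost optimality of invariant convex bodies}
We now prove Theorem \ref{thm:all}. From an isoperimetric region we build a density, we compare it with $F_c$, and we select a superlevel set of $F_c$. The first and last steps follow the proofs of the inequalities of Buser \cite{Buser} and Cheeger, with constants that tend to one. Throughout, $M$ is irreducible, $\Ric=-\kappa\inn{\cdot,\cdot}$, and $C$ denotes a universal constant. Fix an isoperimetric region $E$ of volume $v$, and set $\eta:=I_M(v)/v$.

\subsection{From sets to densities}
\begin{lemma}\label{lem:eta}
We have $\Lambda\leq\eta$ and $\kappa\leq2\pi\eta^2/n$.
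\end{lemma}
\begin{proof}
The Busemann function $b$ of a unit vector $H\in\fa$ is smooth and convex, with $\abs{\nabla b}=1$ and constant Laplacian $\Delta b=\sum_{\alpha>0}m_\alpha\abs{\alpha(H)}>0$. The first variation of $E$ along $\nabla b$ gives
\[
\Lambda v\,\Delta b=\int_{\partial^*E}\bigl(\Delta b-\nabla^2b(\nu,\nu)\bigr)\leq\Per(E)\,\Delta b,
\]
so $\Lambda\leq\eta$. The divergence theorem gives $\Delta b\leq\eta$. Thus $\sum m_\alpha\abs{\alpha(H)}\leq\eta\abs H$ on $\fa$. Averaging over a standard Gaussian vector $H$, we get $(\sum m_\alpha\abs\alpha)^2\leq\frac\pi2\eta^2\dim\fa$.

On the other hand $\kappa\abs H^2=\sum m_\alpha\alpha(H)^2$. The lengths of the roots differ by a factor at most two, and $\sum m_\alpha=n-\dim\fa\geq n/2$. Hence
\[
\kappa\dim\fa=\sum m_\alpha\abs\alpha^2\leq\frac4n\Bigl(\sum m_\alpha\abs\alpha\Bigr)^2\leq\frac{2\pi}n\eta^2\dim\fa.\qedhere
\]
\end{proof}

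\begin{proposition}\label{prop:buser}
There is a probability density $f$ with
\[
\J(f)\leq\Bigl(1+\frac C{\sqrt n}\Bigr)\eta^2,\qquad\Ent(f)\leq\log v+C\sqrt n .
\]
\end{proposition}
\begin{proof}
Put $t_0:=\sqrt n/\eta$ and $\beta:=\eta+\kappa t_0\leq(1+2\pi/\sqrt n)\eta$. A point of $\partial E$ nearest to an exterior point is regular, by Section \ref{sec:regions}. So, up to a null set, $M\setminus\overline E$ is parametrized by the normal geodesics from the regular part of $\partial E$, each up to its cut point. By the Riccati equation, the Jacobian $j(t)$ along such a geodesic satisfies $(\log j)''\leq\kappa$ and $(\log j)'(0)=\Lambda$. Hence $j'\leq\beta j$ for $t\leq t_0$. In particular the $t_0$-neighborhood of $E$ has volume at most $v+\eta v(e^{\beta t_0}-1)/\beta\leq ve^{\beta t_0}$.

Let $\varphi(t):=e^{-\beta t/2}\sin\omega(t_0-t)$, where $\omega t_0\in(\frac\pi2,\pi)$ is chosen so that $\varphi'(0)=0$. On $[0,t_0]$ we have $\varphi\geq0\geq\varphi'$ and $\varphi''+\beta\varphi'=-\lambda\varphi$, with $\lambda=\beta^2/4+\omega^2$. If $t_1$ is the smaller of $t_0$ and the cut time, then
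\[
\int_0^{t_1}(\varphi')^2j=(\varphi\varphi'j)(t_1)-\int_0^{t_1}\varphi\,(\varphi''j+\varphi'j')\leq\lambda\int_0^{t_1}\varphi^2j .
\]
Extend $\varphi$ by zero beyond $t_0$, and let $f$ be the density proportional to $\varphi(\dist(\cdot,E))^2$. Then $\J(f)\leq4\lambda\leq\beta^2+4\pi^2\eta^2/n$. By Jensen's inequality, $\Ent(f)\leq\log v+\beta t_0\leq\log v+\sqrt n+2\pi$.
\end{proof}

\subsection{From densities to convex bodies}
Put $\sigma_c:=\sqrt{\J(F_c)/c}$.

\begin{proposition}\label{prop:cheeger}
We have $\sigma_c\geq\sqrt n$. If $n\geq9$, there is a $K$-invariant convex body $\Omega_0$ with smooth boundary such that
\[
\log\Vol(\Omega_0)\leq\Ent(F_c)+2\sigma_c,\qquad\frac{\Per(\Omega_0)}{\Vol(\Omega_0)}\leq\Bigl(1+\frac C{\sqrt n}\Bigr)\sqrt{\J(F_c)} .
\]
\end{proposition}
\begin{proof}
Write $F=F_c=e^{-\Phi}$, $\J=\J(F)$, $\Ent=\Ent(F)$ and $\sigma=\sigma_c$. The normal coordinates at $o$ are $1$-Lipschitz and have zero mean for $F$. So \eqref{eq:poincare} gives $c\int r^2F\leq n$, and
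\[
n\leq\int F\,\Delta\frac{r^2}2=\int r\inn{\nabla r,\nabla\Phi}F\leq\sqrt{n\J/c}.
\]
This proves $\sigma\geq\sqrt n$.

The function $X:=\Phi-\Ent$ has zero mean for $F$, and by \eqref{eq:poincare} its variance is at most $\sigma^2$. In particular $\int X_-F\leq\sigma/2$. Set
\[
p(L):=\int_{\{X<L\}}F,\qquad q(L):=\int_{\{X<L\}}e^{X-L}F .
\]
By Fubini's theorem $\int_\R q=1$, so we can fix $L\in[\sigma,2\sigma]$ with $q(L)\leq1/\sigma$. The one-sided Chebyshev inequality gives $p:=p(L)\geq\frac12$.

Since $\mu_0=\J+2c\Ent$, Equation \eqref{eq:Phi} can be written as $2\Delta F=(\abs{\nabla\Phi}^2-\J+2cX)F$. The integral of $\Delta F$ over a superlevel set of $F$ is non-positive. Therefore
\[
\int_{\{X<L\}}\abs{\nabla\Phi}^2F\leq\J p+c\sigma=\J\Bigl(p+\frac1\sigma\Bigr).
\]
Let $\tilde F:=(F-e^{-\Ent-L})_+$. Then $\int\tilde F=p-q(L)\geq p-1/\sigma$, and the Cauchy--Schwarz inequality gives $\int\abs{\nabla\tilde F}\leq\sqrt\J\,(p+1/\sigma)$. By the coarea formula, some non-empty set $\Omega_0=\{\Phi<t\}$ with $t\leq\Ent+L$ satisfies
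\[
\frac{\Per(\Omega_0)}{\Vol(\Omega_0)}\leq\frac{\sigma+2}{\sigma-2}\sqrt\J .
\]
This set is convex and $K$-invariant, with smooth boundary. Its volume is at most $e^t$, because $F>e^{-t}$ on it.
\end{proof}

\begin{lemma}\label{lem:parallel}
Let $\Omega_s$ be the $s$-neighborhood of a $K$-invariant convex body $\Omega_0$ with smooth boundary. Then $\Omega_s$ is convex and $K$-invariant, and $\Per(\Omega_s)/\Vol(\Omega_s)$ is non-increasing in $s$.
\end{lemma}
\begin{proof}
The distance to $\Omega_0$ is convex and $K$-invariant. Let $O_s:=\{H\in\fa:\exp(H)o\in\Omega_s\}$. The projection $M\to\overline{\fa^+}$ is $1$-Lipschitz, so $O_s$ is the Euclidean $s$-neighborhood of the convex set $O_0$. Thus $(s,H)\mapsto\delta(H)\chi_{O_s\cap\fa^+}(H)$ is log-concave. Marginals of log-concave functions are log-concave \cite{Prekopa}, so $\log\Vol(\Omega_s)$ is concave. Its derivative is the ratio in the statement.
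\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
By Lemma \ref{lem:range}, the continuous function $c\mapsto\Ent(F_c)+2\sigma_c$ takes all real values. Choose $c$ so that it equals $\log v$. Compare $F_c$ with the density $f$ of Proposition \ref{prop:buser}. Since $c=\J(F_c)/\sigma_c^2$ and $\sigma_c\geq\sqrt n$,
\begin{align*}
\J(F_c)&\leq\J(f)+2c\bigl(\Ent(f)-\Ent(F_c)\bigr)\leq\J(f)+2c\bigl(2\sigma_c+C\sqrt n\bigr)\\
&\leq\Bigl(1+\frac C{\sqrt n}\Bigr)\eta^2+\frac C{\sqrt n}\J(F_c).
\end{align*}
If $n$ exceeds a universal constant $n_0$, we conclude that $\sqrt{\J(F_c)}\leq(1+C/\sqrt n)\eta$. Proposition \ref{prop:cheeger} now gives a body $\Omega_0$ of volume at most $v$ with $\Per(\Omega_0)/\Vol(\Omega_0)\leq(1+C/\sqrt n)\eta$. By Lemma \ref{lem:parallel}, its neighborhood of volume $v$ is the required body $\Omega$.

Up to scaling, there are only finitely many spaces with $n\leq n_0$. In each of them $I_M(v)\geq c_M\max\{v,v^{(n-1)/n}\}$ for some $c_M>0$, by Lemma \ref{lem:eta} and the isoperimetric inequality of \cite{HS}. By Lemma \ref{lem:parallel}, a geodesic ball of volume $v$ has perimeter at most $C_M\max\{v,v^{(n-1)/n}\}$. These cases are covered by taking $\Omega$ to be a ball and enlarging $C$.
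\end{proof}

\begin{thebibliography}{99}
\bibitem{ADNR} M. Agnoletto, M. F. Da Silva, S. Nardulli and R. Resende, \emph{The generalized Cartan--Hadamard conjecture}, arXiv:2610.37817.
\bibitem{BK} F. Barthe and B. Klartag, \emph{Spectral gaps, symmetries and log-concave perturbations}, Bull. Hellenic Math. Soc. 64 (2020), 1--31.
\bibitem{Buser} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 213--230.
\bibitem{Carlen} E. Carlen, \emph{Superadditivity of Fisher's information and logarithmic Sobolev inequalities}, J. Funct. Anal. 101 (1991), 194--211.
\bibitem{Eberlein} P. Eberlein, \emph{Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.
\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. 176 (2012), 349--381.
\bibitem{Gromov} M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.
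\bibitem{Helgason} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.
\bibitem{Helgason2} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem{HS} D. Hoffman and J. Spruck, \emph{Sobolev and isoperimetric inequalities for Riemannian submanifolds}, Comm. Pure Appl. Math. 27 (1974), 715--727.
\bibitem{HH} W.-T. Hsiang and W.-Y. Hsiang, \emph{On the uniqueness of isoperimetric solutions and imbedded soap bubbles in non-compact symmetric spaces, I}, Invent. Math. 98 (1989), 39--58.
\bibitem{Hsiang} W.-Y. Hsiang, \emph{On soap bubbles and isoperimetric regions in non-compact symmetric spaces, I}, T\^ohoku Math. J. 44 (1992), 151--175.
\bibitem{ITT} K. Ishige, A. Takatsu and H. Tokunaga, \emph{Non-preservation of concavity properties by the Dirichlet heat flow on Riemannian manifolds}, arXiv:2405.03982.
\bibitem{John} D. John, \emph{Symmetrization procedures for the isoperimetric problem in symmetric spaces of noncompact type}, arXiv:math/0504405.
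\bibitem{Kalaj} D. Kalaj, \emph{The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type}, arXiv:2607.20055.
\bibitem{Korevaar} N. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. 32 (1983), 603--614.
\bibitem{Kostant} B. Kostant, \emph{On convexity, the Weyl group and the Iwasawa decomposition}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 413--455.
\bibitem{LS} H. B. Lawson and J. Simons, \emph{On stable currents and their application to global problems in real and complex geometry}, Ann. of Math. 98 (1973), 427--450.
\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 109--145 and 223--283.
\bibitem{Morgan1} F. Morgan, \emph{Clusters minimizing area plus length of singular curves}, Math. Ann. 299 (1994), 697--714.
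\bibitem{Morgan2} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003), 5041--5052.
\bibitem{Nardulli} S. Nardulli, \emph{The isoperimetric profile of a smooth Riemannian manifold for small volumes}, Ann. Global Anal. Geom. 36 (2009), 111--131.
\bibitem{Prekopa} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973), 335--343.
\bibitem{Ritore} M. Ritor\'e, \emph{Isoperimetric inequalities in Riemannian manifolds}, Birkh\"auser, 2023.
\bibitem{Silini} L. Silini, \emph{Quantitative $C^1$-stability of spheres in rank one symmetric spaces of non-compact type}, arXiv:2304.02412.
\bibitem{Stam} A. J. Stam, \emph{Some inequalities satisfied by the quantities of information of Fisher and Shannon}, Information and Control 2 (1959), 101--112.
\bibitem{Vazquez} J. L. V\'azquez, \emph{A strong maximum principle for some quasilinear elliptic equations}, Appl. Math. Optim. 12 (1984), 191--202.
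\bibitem{Wang} X. Wang, \emph{On the isoperimetric constant of symmetric spaces of noncompact type}, arXiv:1308.3404.
\end{thebibliography}
\end{document}
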